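\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{corE}{Corollary E}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{Construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\BSp}{B\mathrm{Sp}}
\newcommand{\MTSpin}{\mathsf{MT}\mathrm{Spin}}
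\newcommand{\E}{\mathsf{E}}
\newcommand{\Rp}{\mathcal{R}^{+}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ah}{\widehat{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tor}{\mathrm{tor}}
\DeclareMathOperator{\inddiff}{ind-diff}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\hur}{hur}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Maps}{Maps}
\DeclareMathOperator{\Id}{Id}

\title[Splitting the Index Difference]{Positive Scalar Curvature and the Splitting of the Index Difference}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the index difference, from the space of positive scalar curvature metrics on a compact spin manifold of dimension $\geq 5$ to real $K$-theory, has a homotopy section. This strengthens theorems of Botvinnik, Ebert and Randal-Williams and of Perlmutter.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
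\tableofcontents

\section{Introduction}

Let $W$ be a compact connected spin manifold of dimension $d$, and let $h$ be a metric of positive scalar curvature (psc) on its possibly empty boundary. We write $\Rp(W)_h$ for the space of psc metrics on $W$ that equal $h+dt^2$ on a collar, and we assume throughout that it is non-empty. A metric $g_0\in\Rp(W)_h$ determines Hitchin's \emph{index difference} \cite{Hi, BERW},
\[
\inddiff_{g_0}:\Rp(W)_h\longrightarrow\Omega^{\infty+d+1}\KO .
\]
Let $\A_d:\Omega^\infty\MTSpin(d)\to\Omega^{\infty+d}\KO$ be the map induced by the $\KO$-orientation of the Madsen--Tillmann--Weiss spectrum. Two maps are \emph{weakly homotopic} if they become homotopic after precomposition with any map from a finite complex. Our starting point is the following known theorem.

\begin{thmA}[Botvinnik--Ebert--Randal-Williams; Perlmutter]\leavevmode
\begin{enumerate}
\item[(i)] Let $d\geq6$ and $n=\lfloor d/2\rfloor$. There is a map $\rho:\Omega^{\infty+d+1-2n}\MTSpin(2n)\to\Rp(W)_h$ such that $\inddiff_{g_0}\circ\rho$ is weakly homotopic to $\Omega^{d+1-2n}\A_{2n}$.
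\item[(ii)] Let $d=5$ and let $W$ be closed and simply connected. There is a map $\rho:\Omega^{\infty+1}\MTSpin(5)\to\Rp(W)$ such that $\Omega(\inddiff_{g_0}\circ\rho)$ is homotopic, up to sign, to $\Omega^2\A_5$.
\end{enumerate}
In both cases $\rho$ can be chosen to send the basepoint to $g_0$.
\end{thmA}

Part (i) is \cite[Theorems B and C]{BERW}, and part (ii) is the case $\theta=\Spin$, $k=2$, $d=5$ of \cite[Theorem B]{Pe}. For the basepoint, see the remark after \cite[Theorem B]{ERW22}, and \cite[Section 1.1]{Pe}. Perlmutter's theorem covers every $d\geq5$ and a range of tangential structures, and his map extends over the infinite loop space of a Thom spectrum of Morse jets. In all of these results, one particular map into $\Omega^{\infty+d+1}\KO$ is lifted to the space of metrics. Our main theorem lifts the identity map.

\begin{thmB}
Let $W$ be a compact connected spin manifold of dimension $d\geq5$, and let $g_0\in\Rp(W)_h$. There is a map
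\[
s:\Omega^{\infty+d+1}\KO\longrightarrow\Rp(W)_h,
\]
sending the basepoint to $g_0$, such that $\inddiff_{g_0}\circ s$ is homotopic to the identity.
\end{thmB}

Thus every map from a CW complex to $\Omega^{\infty+d+1}\KO$ factors through $\Rp(W)_h$ up to homotopy. This includes the orientation maps for all the tangential structures of \cite{Pe}, with no connectivity condition on $W$ and no extra looping in odd dimensions. We also obtain the following.

\begin{corC}
Let $W$ and $g_0$ be as in Theorem B.
\begin{enumerate}
\item[(i)] The map $\pi_k(\Rp(W)_h,g_0)\to\KO_{k+d+1}$ is surjective for all $k\geq0$, and is a split surjection of groups for $k\geq1$.
\item[(ii)] The index difference induces a split injection in every cohomology theory.
\item[(iii)] Every path component of $\Rp(W)_h$ is weakly equivalent to a product $\Omega_0^{\infty+d+1}\KO\times F$, where $F$ is the homotopy fibre of the index difference based in that component.
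\end{enumerate}
\end{corC}

Let us compare this with earlier work. The map in (i) was known to be rationally surjective, and surjective onto the groups $\Z/2$, by \cite[Theorem A]{BERW} for $d\geq6$ and by \cite[Corollary C]{Pe} for closed simply connected $5$-manifolds. For $d\geq 6$ the surjections onto $\Z/2$ were split in \cite{CSS}. The strongest integral results that we know of are \cite[Theorems D--G]{BERW}, which assume $d\geq6$. They give:
\begin{itemize}
\item surjectivity in degrees $k<d$, for $d$ even;
\item a bound, away from $2$, on the index of the image in terms of integers $A(m,n)$ built from Bernoulli numbers, together with a computer verification that $A(m,2)=1$ for $m\leq45401$;
\item a $p$-local splitting of the round component of $\Rp(S^d)$, when $p$ is an odd regular prime dividing no number $2^{2m-1}-1$;
\item injectivity on $\F_2$-cohomology, for $\Rp(S^d)$.
\end{itemize}
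The third item omits the prime $2$, all primes $p\equiv7\pmod 8$, and all irregular primes. Theorem B has no restriction on the degree or the prime, and involves no localization. Along the way we prove that $A(m,2)=1$ for all $m$ (Corollary \ref{cor:gcd}).

Theorem B is deduced from Theorem A and the following result in homotopy theory, whose proof takes up most of the paper.

\begin{thmD}
The map $\A_4:\Omega^\infty\MTSpin(4)\to\Omega^{\infty+4}\KO\simeq\Z\times\BSp$ has a based right homotopy inverse.
\end{thmD}

The number $4$ cannot be lowered (Remark \ref{rem:sharp}). Theorem D also applies to the index difference $\inddiff^G$ of \cite{ERW19}, which is associated to a map $W\to BG$ and takes values in the real $K$-theory of the reduced group $C^*$-algebra $C^*_rG$.

\begin{corE}
Let $d\geq6$ be even and let $W\to BG$ be split surjective on fundamental groups. Suppose that $BG$ is homotopy equivalent to a compact codimension zero submanifold of $\R^N$, and that $G$ satisfies the Baum--Connes conjecture. Then, for a suitable basepoint, the map
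\[
\Omega^j\inddiff^G:\Omega^j\Rp(W)_h\longrightarrow\Omega^{\infty+d+1+j}\KO(C^*_rG)
\]
has a right homotopy inverse for every $j\geq\max(0,N+3-d)$.
\end{corE}

For larger classes of groups, \cite[Theorems B and C]{ERW19} give surjectivity on homotopy groups after stabilizing with a Bott manifold, or rationally in a range of degrees. For finitely generated free groups and surface groups, Corollary E applies with $j=0$.

The case $d=5$ of Theorem B and Corollary C relies on Theorem A(ii), which is taken from the preprint \cite{Pe}. Everything else relies only on published results. We prove nothing about metrics on $4$-manifolds, and we do not claim that $s$ is an infinite loop map.

\subsection{Outline of the methods}
To prove Theorem D we construct a stable map $\Sigma^\infty\BSp\to\MTSpin(4)$. There are three steps.

The first step reduces the problem to one prime and one degree at a time. Sections at the individual primes need not assemble to an integral section, because $\BSp$ is infinite dimensional. We show that they can be assembled once there are enough $p$-local maps out of $\BSp$ to account for almost all of $\pi_{4n}\MTSpin(4)$.

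The second step produces these maps. By the Segal--Becker splitting it is enough to map out of $\CP^\infty$ or $\HP^\infty$. We do so by subtracting an Adams operation from the identity of a Thom spectrum, which kills its bottom cell. For $\CP^\infty$ this device is due to Madsen--Schlichtkrull and Madsen--Tillmann \cite{MS, MT}, and it underlies the odd-primary results of \cite[Section 5]{BERW}. We apply it to a family of bundles of real rank four. At the prime $2$ we use a quaternionic version, based on Sullivan's self-maps of $\HP^\infty$.

The third step is arithmetic. We must show that the $m$-th $\Ah$-polynomial in two Pontryagin roots is non-zero modulo every prime $p\geq2m+3$. Its coefficients involve only the Bernoulli numbers up to $B_{2m}$, and $p$ may be far larger than $m$. If the polynomial vanishes, a reciprocity law for Dedekind-type sums spreads the vanishing over a full period of the Kummer congruences. This contradicts a class number bound. The idea of playing products of $p$-adic zeta values against Carlitz's bound \cite{Ca} on the index of irregularity comes from the proof of Harder's theorem on denominators of Eisenstein classes, as given by Bekki and Sakamoto \cite{BS}. We do not use that theorem.

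\subsection{Organization}
Section \ref{sec:prelim} fixes notation and recalls the results we quote. Section \ref{sec:psc} deduces Theorem B and Corollaries C and E from Theorem D. The three steps above are carried out in Sections \ref{sec:assemble}, \ref{sec:local} and \ref{sec:arith}.

\section{Preliminary Constructions}\label{sec:prelim}

\subsection{Thom spectra and $\KO$-orientations}
If $V\to X$ is an oriented vector bundle of rank $r$, we write $X^{-V}$ for the Thom spectrum of $-V$, and identify $H_i(X^{-V})$ with $H_{i+r}(X)$ by the Thom isomorphism. By definition $\MTSpin(d)=B\Spin(d)^{-\gamma}$, where $\gamma$ is the universal bundle. The Atiyah--Bott--Shapiro Thom class is a map $\lambda_d:\MTSpin(d)\to\Sigma^{-d}\KO$, and $\A_d=\Omega^\infty\lambda_d$. For $d\geq4$, adding a trivial bundle gives a map
\begin{equation}\label{eq:eta}
\eta_d:\MTSpin(4)\longrightarrow\Sigma^{d-4}\MTSpin(d)\qquad\text{with}\qquad\Sigma^{d-4}\lambda_d\circ\eta_d\simeq\lambda_4 .
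\end{equation}
We abbreviate $\E=\MTSpin(4)$ and $\alpha=\lambda_4$. The homotopy groups of $\E$ are finitely generated, and the Hurewicz map $\hur:\pi_i\E\to H_i(\E)$ has finite kernel and cokernel.

The spectrum $\Sigma^{-4}\KO$ represents quaternionic $K$-theory. By the Chern character of a quaternionic class we mean that of the underlying complex class. For $n\geq1$, the group $\pi_{4n-1}\BSp$ is zero, $\pi_{4n+1}\BSp$ is finite, and $\pi_{4n}\BSp$ is infinite cyclic. Choose a generator $\kappa_n$ of the last group whose Chern character $\varepsilon_n$ is positive; then $\varepsilon_n\in\{1,2\}$. Under the Thom isomorphism, $\ch\alpha$ corresponds to $\Ah(\gamma)$. Hence for any prime $p$,
\begin{equation}\label{eq:alpha}
\alpha(\xi)=\varepsilon_n^{-1}\,\langle\Ah(\gamma),\hur\xi\rangle\,\kappa_n\qquad\text{for }\xi\in\pi_{4n}(\E)_{(p)} .
\end{equation}

Define the Bernoulli numbers by $t/(e^t-1)=\sum B_jt^j/j!$, and put
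\[
\frac{t/2}{\sinh(t/2)}=\sum_{i\geq0}c_it^{2i},\qquad c_i=\frac{(2^{1-2i}-1)B_{2i}}{(2i)!},\qquad
\Ah_m(a,b)=\sum_{i+j=m}c_ic_j\,a^{2i}b^{2j}.
\]
Thus $\Ah_m(a,b)$ is the degree $4m$ part of the $\Ah$-class of a bundle with Pontryagin roots $a,b$. The identity $\bigl(\frac{t/2}{\sinh(t/2)}\bigr)^2=-t^2\frac{d}{dt}\frac1{e^t-1}$ gives
\begin{equation}\label{eq:diag}
(2m-2)!\,\Ah_m(1,1)=-\frac{B_{2m}}{2m}\qquad(m\geq1).
\end{equation}

\subsection{The Segal--Becker splitting}
Let $L\to\CP^\infty$ and $\Lambda\to\HP^\infty$ be the universal complex and quaternionic line bundles, and let $x=c_1(L)$. The standard map $\CP^\infty\to\HP^\infty$ pulls $\Lambda$ back to $L\oplus L^{-1}$. Let $y\in H^4(\HP^\infty)$ be the generator that pulls back to $x^2$. We write $[\CP^i]$ and $[\HP^i]$ for the homology classes dual to $x^i$ and $y^i$.

\begin{theorem}[Segal \cite{Se}, Becker \cite{Be}; see also \cite{Ko}]
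The infinite loop maps $Q(\CP^\infty)\to BU$ and $Q(\HP^\infty)\to\BSp$ that extend the classifying maps of $L-1$ and $\Lambda-1$ have right homotopy inverses.
\end{theorem}

Precompose the first of these inverses with the forgetful map $\BSp\to BU$, and take adjoints. This gives stable maps
\[
\tau_{\mathbb C}:\Sigma^\infty\BSp\to\Sigma^\infty\CP^\infty,\qquad
\tau_{\mathbb H}:\Sigma^\infty\BSp\to\Sigma^\infty\HP^\infty .
\]
Since $\ch(L-1)=e^x-1$, and $\ch(\Lambda-1)$ pulls back to $e^x+e^{-x}-2$, comparing Chern characters shows that
\begin{equation}\label{eq:tau}
\hur(\tau_{\mathbb C}\kappa_n)=\varepsilon_n(2n)!\,[\CP^{2n}],\qquad
\hur(\tau_{\mathbb H}\kappa_n)=\tfrac12\varepsilon_n(2n)!\,[\HP^{n}].
\end{equation}

\subsection{Spaces of metrics}
Let $g_\tor$ be a torpedo metric on $D^d$, with round boundary metric $h_\circ$. Fix a disk $D^d$ in the interior of $W$, and let $W'$ be the complement of its interior. We need two standard results.

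\begin{theorem}[Chernysh; see \cite{EF}]\label{thm:chernysh}
For $d\geq3$, the map $\Rp(W')_{h\sqcup h_\circ}\to\Rp(W)_h$, $g\mapsto g\cup g_\tor$, is a weak homotopy equivalence.
\end{theorem}

\begin{theorem}[{\cite[Section 3.4]{BERW}}]\label{thm:additivity}
Let $W=W_1\cup W_2$ be cut along a closed hypersurface, and let $g_1,g_2$ be psc metrics on the two pieces with the same boundary value along it. Then the map $g\mapsto\inddiff_{g_1\cup g_2}(g\cup g_2)$, defined on psc metrics on $W_1$ with the boundary values of $g_1$, is homotopic to $\inddiff_{g_1}$.
\end{theorem}

\section{Sections of the Index Difference}\label{sec:psc}

In this section we assume Theorem D, and fix a based right homotopy inverse $\sigma$ of $\A_4$. Write $K_d=\Omega^{\infty+d+1}\KO$, so that $\Omega^{d-3}\sigma$ is a map $K_d\to\Omega^{\infty+d-3}\E$.

\subsection{Proof of Theorem B}
We begin with the disk.

\begin{proposition}\label{prop:disk}
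For $d\geq5$ there is a based map $s_D:K_d\to\Rp(D^d)_{h_\circ}$ such that $\inddiff_{g_\tor}\circ s_D$ is homotopic to the identity.
\end{proposition}

\begin{proof}
It suffices to find a based map $s'$ for which $\inddiff_{g_\tor}\circ s'$ is a weak equivalence, since we can then precompose with a homotopy inverse.

For $d\geq6$, apply Theorem A(i) to $(D^d,g_\tor)$ and set $s'=\rho\circ\Omega^{\infty+d-3}\eta_{2n}\circ\Omega^{d-3}\sigma$. By \eqref{eq:eta}, $\inddiff_{g_\tor}\circ s'$ is weakly homotopic to the identity. The components of $K_d$ are simple, so this map is a weak equivalence.

For $d=5$, apply Theorem A(ii) to $S^5$ with the metric $g_\tor\cup g_\tor$, and consider
\[
\rho\circ\Omega^{\infty+2}\eta_5\circ\Omega^2\sigma:K_5\longrightarrow\Rp(S^5).
\]
Its composite with the index difference induces $\pm1$ on $\pi_k$ for all $k\geq1$. As $\pi_0K_5=\KO_6=0$, that composite is a weak equivalence. By Theorem \ref{thm:chernysh} the displayed map lifts, up to based homotopy, to $\Rp(D^5)_{h_\circ}$. By Theorem \ref{thm:additivity} the lift can be taken as $s'$.
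\end{proof}

\begin{proof}[Proof of Theorem B, assuming Theorem D]
Moving $g_0$ along a path does not change the homotopy class of $\inddiff_{g_0}$. So by Theorem \ref{thm:chernysh} we may assume that $g_0=g\cup g_\tor$. Set $s(z)=g\cup s_D(z)$. Theorem \ref{thm:additivity} gives $\inddiff_{g_0}\circ s\simeq\inddiff_{g_\tor}\circ s_D\simeq\Id$.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary C]
Parts (i) and (ii) are immediate from Theorem B. For (iii), let $R$ be a path component of $\Rp(W)_h$, and base it at a metric $g\cup g_\tor$. Let $R'$ be the component of $g$ in $\Rp(W')_{h\sqcup h_\circ}$, so that $R'\to R$ is a weak equivalence. Let $K^0_d$ be the basepoint component of $K_d$. We take $F$ to be the homotopy fibre of $R'\to R\to K_d^0$, with projection $i:F\to R'$. Consider the map
\[
F\times K_d^0\longrightarrow R,\qquad(f,z)\longmapsto i(f)\cup s_D(z).
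\]
It restricts to the fibre inclusion on the first factor, and to a section of the index difference on the second. The section shows that $F$ is connected and that the long exact sequence of homotopy groups breaks into split short exact sequences. So the map is bijective on all homotopy groups.
\end{proof}

\begin{proof}[Proof of Corollary E]
Let $\nu:\KO\wedge BG_+\to\KO(C^*_rG)$ be the assembly map. The group $G$ is torsion-free, so the Baum--Connes conjecture says that $\nu$ is an equivalence. By \cite[Theorem A]{ERW19} there is a map
\[
\Psi:\Omega^{\infty+1}(\MTSpin(d)\wedge BG_+)\longrightarrow\Rp(W)_h
\]
whose composite with $\inddiff^G$ is homotopic to $\Omega^{\infty+1}(\Sigma^{-d}\nu\circ(\lambda_d\wedge\Id))$. We use $\Psi(*)$ as the basepoint. By \eqref{eq:eta} it is enough to find a right homotopy inverse of $\Omega^{\infty+i}(\alpha\wedge\Id_{BG_+})$, where $i=d-3+j\geq N$. Let $U\subset\R^N$ be the given model of $BG$. Atiyah duality gives an equivalence
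\[
\Omega^{\infty+i}(Y\wedge U_+)\simeq\Maps\nolimits_*\bigl(\Sigma^{i-N}(U/\partial U),\,\Omega^\infty Y\bigr),
\]
natural in the spectrum $Y$. Postcomposition with $\sigma$ is the required inverse.
\end{proof}

\section{Assembling Local Maps}\label{sec:assemble}

\subsection{Reduction to a local statement}

\begin{defn}
For $n\geq1$ and a prime $p$, let $J_{n,p}\subset\pi_{4n}(\E)_{(p)}$ be the set of elements $\varphi\circ\kappa_n$, where $\varphi$ ranges over all stable maps $\Sigma^\infty\BSp\to\E_{(p)}$. It is a $\Z_{(p)}$-submodule.
\end{defn}

The following is the main technical result of the paper. It is proved in Section \ref{sec:local}.

\begin{theorem}\label{thm:local}
Let $n\geq1$.
\begin{enumerate}
\item[(a)] The submodule $J_{n,p}$ has finite index in $\pi_{4n}(\E)_{(p)}$ for every $p$, and index one for all but finitely many $p$.
\item[(b)] For every $p$ we have $\alpha(J_{n,p})=\pi_{4n}(\BSp)_{(p)}$.
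\end{enumerate}
\end{theorem}

Give $X=\BSp$ its Schubert cell structure. All cells have dimension divisible by $4$, and there are finitely many in each dimension. Let $X_n$ be the $4n$-skeleton; $X_0$ is a point. For a spectrum $Y$, write $[X_n,Y]$ for the group of stable maps $\Sigma^\infty X_n\to Y$. For an abelian group $A$, write $C_n(A)=\Hom(H_{4n}(X),A)$. There is an exact sequence, natural in $Y$,
\begin{equation}\label{eq:cells}
C_n(\pi_{4n}Y)\xrightarrow{\ q\ }[X_n,Y]\longrightarrow[X_{n-1},Y]\longrightarrow C_n(\pi_{4n-1}Y).
\end{equation}
On the finite complexes $X_n$, all of these groups commute with localization of $Y$.

\begin{lemma}\label{lem:extend}
If $\delta\in C_n(J_{n,p})$, then $q(\delta)\in[X_n,\E_{(p)}]$ extends over $X$.
\end{lemma}

\begin{proof}
By additivity we may assume that $\delta$ takes the value $\varphi\circ\kappa_n$ on one cell and vanishes on the others. Let $v:X_n\to S^{4n}\to\BSp$ be the collapse onto that cell followed by $\kappa_n$. Then $q(\delta)=\varphi\circ\Sigma^\infty v$. The map of spaces $v$ extends over $X$, because $\pi_{4j-1}\BSp=0$ for all $j\geq1$.
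\end{proof}

\subsection{Proof of Theorem D}

\begin{proof}[Proof of Theorem D, assuming Theorem \ref{thm:local}]
By Theorem \ref{thm:local}(a) and the Chinese remainder theorem, the homomorphism
\begin{equation}\label{eq:crt}
\pi_{4n}\E\longrightarrow\prod_p\pi_{4n}(\E)_{(p)}/J_{n,p}
\end{equation}
is a surjection onto a finite group. Its kernel $J_n$ satisfies $(J_n)_{(p)}=J_{n,p}$ for all $p$. So Theorem \ref{thm:local}(b) gives $\alpha(J_n)=\pi_{4n}\BSp$.

Let $\iota\in[X,\Sigma^{-4}\KO]$ be the tautological class. We construct classes $f_n\in[X_n,\E]$, each extending the previous one, such that:
\begin{enumerate}
\item[(1)] $\alpha f_n=\iota|_{X_n}$;
\item[(2)] for every prime $p$, the image of $f_n$ in $[X_n,\E_{(p)}]$ extends over $X$.
\end{enumerate}
Take $f_0=0$. Suppose that $f_{n-1}$ is given, and choose extensions $F_p\in[X,\E_{(p)}]$ as in (2). The image of $f_{n-1}$ in $C_n(\pi_{4n-1}\E)$ vanishes after localizing at each prime, so it is zero. Hence $f_{n-1}$ has an extension $f'\in[X_n,\E]$. By \eqref{eq:cells},
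\[
F_p|_{X_n}-f'=q(\delta_p)\qquad\text{for some }\delta_p\in C_n(\pi_{4n}(\E)_{(p)}).
\]
Since \eqref{eq:crt} is onto and $H_{4n}(X)$ is free, there is a single $\delta\in C_n(\pi_{4n}\E)$ with $\delta-\delta_p\in C_n(J_{n,p})$ for all $p$.

The class $\iota|_{X_n}-\alpha(f'+q(\delta))$ vanishes on $X_{n-1}$. By \eqref{eq:cells} and the equality $\alpha(J_n)=\pi_{4n}\BSp$, it equals $\alpha q(\delta')$ for some $\delta'\in C_n(J_n)$. Put
\[
f_n=f'+q(\delta+\delta').
\]
This class extends $f_{n-1}$ and satisfies (1). At the prime $p$ it equals $F_p|_{X_n}+q(\delta-\delta_p+\delta')$, so it satisfies (2) by Lemma \ref{lem:extend}. This completes the induction.

By the Milnor sequence there is a class $f\in[X,\E]$ that restricts to every $f_n$. The groups $[\Sigma X_n,\Sigma^{-4}\KO]$ are finite, so their $\lim^1$ vanishes and $\alpha f=\iota$. The adjoint $\sigma_0:\BSp\to\Omega^\infty\E$ of $f$ is therefore a based section of $\A_4$ over the basepoint component.

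Finally, the Pontryagin--Thom class $[K3]\in\pi_0\E$ of a $K3$ surface maps to a generator of $\KO_4$. The formula $\sigma(j,z)=j[K3]+\sigma_0(z)$ extends $\sigma_0$ to a section over $\Z\times\BSp$.
\end{proof}

\begin{remark}\label{rem:sharp}
The analogue of Theorem D fails for $\MTSpin(3)$. The degree eight part of the $\Ah$-class is $(7p_1^2-4p_2)/5760$, and $p_2=0$ for a bundle of rank three. So the image of $\pi_5\MTSpin(3)\to\KO_8\cong\Z$ lies in $7\Z$.
\end{remark}

\section{Maps out of Projective Spaces}\label{sec:local}

In this section we prove Theorem \ref{thm:local}, up to an arithmetic statement that is deferred to Section \ref{sec:arith}. For each odd prime $p$, fix a positive integer $\ell$ that is a primitive root modulo $p^2$. For $p=2$, put $\ell=3$.

\subsection{The local maps}

\begin{lemma}\label{lem:thom}
Let $f:Y\to Y'$ be a map of connected CW complexes, and let $V\to Y$ and $V'\to Y'$ be oriented vector bundles of the same rank. Suppose that there is a fibrewise map of sphere bundles $S(V)\to S(f^*V')$ whose degree $r$ on the fibres is prime to $p$. Then there is a map $(Y^{-V})_{(p)}\to(Y'^{-V'})_{(p)}$ that induces $f_*$ on homology, under the Thom isomorphisms.
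\end{lemma}

\begin{proof}
Suspend the fibrewise map and take its fibrewise Spanier--Whitehead dual. This yields a map $Y^{-f^*V'}\to Y^{-V}$ that acts on homology as multiplication by $r$. It is therefore a $p$-local equivalence. Compose $r$ times its inverse with the canonical map $Y^{-f^*V'}\to Y'^{-V'}$.
\end{proof}

\begin{Construction}\label{con:complex}
Write $P=\CP^\infty$ and let $j\in\{1,2\}$. The fibrewise map $S(L)\to S(L^\ell)$, $z\mapsto z^{\otimes\ell}$, has degree $\ell$, and its $j$-fold join has degree $\ell^j$. Apply Lemma \ref{lem:thom} to the self-map of $P$ that classifies $L^\ell$. We obtain a self-map $\psi$ of $(P^{-jL})_{(p)}$ that multiplies $[\CP^i]$ by $\ell^i$.

Since $S(L)$ is contractible, there is a cofibre sequence
\[
S^{-2j}\longrightarrow P^{-jL}\longrightarrow P^{-(j-1)L},
\]
in which the second map sends $[\CP^i]$ to $[\CP^{i-1}]$. The map $\Id-\psi$ is zero on the lowest homology group, so it is null on $S^{-2j}$ by the Hurewicz theorem. It therefore factors through a map
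\[
u_j:(P^{-(j-1)L})_{(p)}\longrightarrow(P^{-jL})_{(p)},\qquad[\CP^{i-1}]\longmapsto(1-\ell^i)[\CP^i].
\]

Now let $a$ be a positive odd integer prime to $p$. The bundle $L^a\oplus L$ is spin, so it is classified by a map $f_a:P\to B\Spin(4)$. There is a fibrewise map $S(2L)\to S(L^a\oplus L)$ of degree $a$, so Lemma \ref{lem:thom} gives a map $(P^{-2L})_{(p)}\to\E_{(p)}$. We define $\theta_a$ to be the composite
\[
\Sigma^\infty P\longrightarrow(\Sigma^\infty P_+)_{(p)}\xrightarrow{\ u_1\ }(P^{-L})_{(p)}\xrightarrow{\ u_2\ }(P^{-2L})_{(p)}\longrightarrow\E_{(p)},
\]
where the first map comes from the stable splitting of $P_+$.
\end{Construction}

For $n\geq1$ put $z_{n,a}=(f_a)_*[\CP^{2n+2}]\in H_{4n+4}(B\Spin(4))=H_{4n}(\E)$. By construction,
\begin{equation}\label{eq:theta}
(\theta_a)_*[\CP^{2n}]=(1-\ell^{2n+1})(1-\ell^{2n+2})\,z_{n,a},\qquad\langle\Ah(\gamma),z_{n,a}\rangle=\Ah_{n+1}(a,1).
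\end{equation}
The element $\xi_{n,a}=\theta_a\tau_{\mathbb C}\kappa_n$ lies in $J_{n,p}$. By \eqref{eq:alpha} and \eqref{eq:tau} it satisfies
\begin{align}
\hur(\xi_{n,a})&=\varepsilon_n(2n)!\,(1-\ell^{2n+1})(1-\ell^{2n+2})\,z_{n,a},\label{eq:hur}\\
\alpha(\xi_{n,a})&=\mu_n(a)\,\kappa_n,\quad\text{where}\quad\mu_n(a)=(2n)!\,(1-\ell^{2n+1})(1-\ell^{2n+2})\,\Ah_{n+1}(a,1).\label{eq:mu}
\end{align}

\subsection{Proof of Theorem \ref{thm:local}, part (a)}
We have $H^*(B\Spin(4);\Q)=\Q[p_1,e]$, and
\[
\langle p_1^ie^{n+1-i},z_{n,a}\rangle=a^{n+1}(a+a^{-1})^i\qquad(0\leq i\leq n+1).
\]
The function $a+a^{-1}$ is injective on positive integers. By the Vandermonde determinant, the classes $z_{n,a}$ for any $n+2$ distinct positive odd values of $a$ form a basis of $H_{4n}(\E;\Q)$. For a given $p$, choose these values prime to $p$. The scalar in \eqref{eq:hur} is non-zero, so $J_{n,p}$ spans $\pi_{4n}(\E)\otimes\Q$ and hence has finite index.

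Next take $a=1,3,\dots,2n+3$. The corresponding classes $z_{n,a}$ generate a subgroup of finite index in $H_{4n}(\E)$, which does not depend on $p$. Suppose that $p>2n+3$, and that $p$ divides neither this index nor the order of the kernel of $\hur:\pi_{4n}\E\to H_{4n}(\E)$. These conditions exclude only finitely many primes. The chosen values of $a$ are then prime to $p$. The scalar in \eqref{eq:hur} is a $p$-local unit, because $\ell$ has order $p-1>2n+2$ modulo $p$. So $\hur$ maps $J_{n,p}$ onto $H_{4n}(\E)_{(p)}$. As $\hur$ is $p$-locally injective, $J_{n,p}=\pi_{4n}(\E)_{(p)}$.\qed

\subsection{Proof of Theorem \ref{thm:local}, part (b), for $p=2$}
Sullivan \cite[Chapter 5]{Su} showed that every odd square is the degree on $H^4$ of a self-map of $\HP^\infty$. Choose such a map $f$ with $f^*y=9y$. The total space $S(\Lambda)$ is contractible, so the composite of $S(\Lambda)\to\HP^\infty$ with $f$ lifts to $S(\Lambda)$. A lift is the same as a fibrewise map $S(\Lambda)\to S(f^*\Lambda)$, and comparing Euler classes shows that its degree is $9$. By Lemma \ref{lem:thom} there is a $2$-local self-map $\psi$ of $(\HP^\infty)^{-\Lambda}$ that multiplies $[\HP^i]$ by $9^i$.

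We argue as in Construction \ref{con:complex}, using the cofibre sequence
\[
S^{-4}\longrightarrow(\HP^\infty)^{-\Lambda}\longrightarrow\Sigma^\infty\HP^\infty_+ .
\]
The map $\Id-\psi$ factors through $\Sigma^\infty\HP^\infty_+$. With $m=n+1$, the resulting map sends $[\HP^n]$ to $\pm(1-9^m)[\HP^m]$. Compose it with the map $(\HP^\infty)^{-\Lambda}\to\E$ given by regarding $\Lambda$ as a spin bundle of rank four, and call the result $\theta_{\mathbb H}:\Sigma^\infty\HP^\infty\to\E_{(2)}$.

We have $\Ah(\Lambda)=\sum_i\Ah_i(1,1)y^i$. So \eqref{eq:alpha}, \eqref{eq:diag} and \eqref{eq:tau} give
\[
\alpha(\theta_{\mathbb H}\tau_{\mathbb H}\kappa_n)=\pm\frac{(9^m-1)B_{2m}}{4m}\,\kappa_n .
\]
The $2$-adic valuation of $9^m-1$ is $3+v_2(m)$, and that of $B_{2m}$ is $-1$ by the von Staudt--Clausen theorem. The coefficient is therefore a $2$-local unit. Since $\theta_{\mathbb H}\tau_{\mathbb H}\kappa_n\in J_{n,2}$, this proves part (b) for $p=2$.\qed

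\subsection{Proof of Theorem \ref{thm:local}, part (b), for odd $p$}
By \eqref{eq:mu} it is enough to find, for each $n\geq1$, a value of $a$ for which $\mu_n(a)$ is a $p$-local unit. We first reduce to small $n$.

\begin{lemma}\label{lem:periodic}
If $n,n'\geq1$ and $2n\equiv2n'\pmod{p-1}$, then $\mu_n(a)\equiv\mu_{n'}(a)\pmod p$.
\end{lemma}

\begin{proof}
Let $\zeta$ be the class in $p$-local complex $K$-theory of $P$ that underlies $\alpha\theta_a$. By \eqref{eq:theta}, $\mu_n(a)=(2n)!\,\langle\ch\zeta,[\CP^{2n}]\rangle$. On $\CP^N$ with $N\geq\max(2n,2n')$, write $\zeta=\sum_{j=0}^Nr_jL^j$ with $r_j\in\Z_{(p)}$. Then $\mu_n(a)=\sum r_jj^{2n}$ and $\mu_{n'}(a)=\sum r_jj^{2n'}$. These are congruent by Fermat's theorem.
\end{proof}

When $2i\leq p-3$, the number $c_i$ lies in $\Z_{(p)}$ by the von Staudt--Clausen theorem. The arithmetic input that we need is the following.

\begin{theorem}\label{thm:arith}
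Let $p$ be a prime and let $4\leq2m\leq p-3$. Then the polynomial $\Ah_m(a,b)\in\Z_{(p)}[a,b]$ is non-zero modulo $p$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:local}(b) for odd $p$, assuming Theorem \ref{thm:arith}]
By Lemma \ref{lem:periodic} we may assume that $2\leq2n\leq p-1$. Put $m=n+1$, so that $4\leq2m\leq p+1$. The factor $1-\ell^{2m-1}$ of $\mu_n(a)$ is a unit, because $2m-1$ is odd and $p-1$ is even.

Suppose first that $2m\leq p-3$. Then $(2n)!$ and $1-\ell^{2m}$ are units. By Theorem \ref{thm:arith}, $\Ah_m(a,1)$ reduces to a non-zero polynomial of degree at most $p-3$. So some element of $\F_p^\times$ is not a root. For a positive odd representative $a$ of that element, $\mu_n(a)$ is a unit.

Otherwise $2m=p\pm1$, and we take $a=1$. By \eqref{eq:diag},
\[
\mu_n(1)=-(1-\ell^{2m-1})(1-\ell^{2m})\frac{B_{2m}}{2m}.
\]
If $p-1$ divides $2m$, then $1-\ell^{2m}$ has $p$-adic valuation $1$ and $B_{2m}/2m$ has valuation $-1$. If not, then $p\geq5$ and $2m=p+1$. In that case $1-\ell^{2m}$ is a unit, and $B_{2m}/2m\equiv B_2/2=1/12$ by Kummer's congruence. Either way $\mu_n(1)$ is a unit.
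\end{proof}

\section{The $\Ah$-Polynomials Modulo a Prime}\label{sec:arith}

It remains to prove Theorem \ref{thm:arith}. Let $p\geq7$ be a prime. For a non-zero even residue class $r$ modulo $p-1$, define
\[
w_r=(2^{1-r}-1)\frac{B_r}{r}\bmod p\ \in\F_p,
\]
using the representative with $2\leq r\leq p-3$. Let $\cZ$ be the set of non-zero even classes $r$ with $w_r=0$. We show that $\cZ$ contains fewer than half of the $(p-1)/2$ even classes, whereas a counterexample to Theorem \ref{thm:arith} would force it to contain at least half.

Let $\omega:\F_p^\times\to\Z_p^\times$ be the Teichm\"uller character, and let $B_s(t)$ be the $s$-th Bernoulli polynomial. We use the following facts about $p$-adic $L$-functions \cite[Proposition 4.1, Theorem 5.11 and Corollary 5.13]{Wa}. For even $r$ with $2\leq r\leq p-3$ and any $s\geq1$, the number
\begin{equation}\label{eq:kummer}
-L_p(1-s,\omega^r)=\frac{p^{s-1}}{s}\sum_{u=1}^{p-1}\omega^{r-s}(u)B_s(u/p)
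\end{equation}
lies in $\Z_p$, and its class modulo $p$ does not depend on $s$. Taking $s=r$ shows that this class is $B_r/r$.

\subsection{Counting zeros}
The class number estimate in the next proof is classical (see \cite{Ca, Me}). We include the argument because the constant matters.

\begin{proposition}\label{prop:count}
We have $|\cZ|<(p-1)/4$.
\end{proposition}

\begin{proof}
Let $i$ be the number of even $r\in[2,p-3]$ with $p\mid B_r$, and let $i'$ be the number with $2^{r-1}\equiv1\pmod p$. Then $|\cZ|\leq i+i'$.

For an odd character $\chi$ modulo $p$, put $B_{1,\chi}=\sum_{u=1}^{p-1}\chi(u)(u/p-1/2)$. The relative class number of the $p$-th cyclotomic field is
\[
h^-=2p\prod_{\chi\text{ odd}}\bigl(-\tfrac12B_{1,\chi}\bigr)
\]
by \cite[Theorem 4.17]{Wa}. The number $pB_{1,\omega^{-1}}$ is a $p$-adic unit. For the other odd characters, \eqref{eq:kummer} with $s=1$ gives $B_{1,\omega^{r-1}}\equiv B_r/r$. Hence $p^i$ divides the positive integer $h^-$.

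Now regard the characters as complex valued. Parseval's identity gives
\[
\sum_{\chi\text{ odd}}|B_{1,\chi}|^2=(p-1)\sum_{u=1}^{p-1}\Bigl(\frac up-\frac12\Bigr)^2=\frac{(p-1)^2(p-2)}{12p}.
\]
So the mean of $|B_{1,\chi}/2|^2$ over the $(p-1)/2$ odd characters is less than $p/24$. By the inequality of arithmetic and geometric means,
\[
p^i\leq h^-<2p\,(p/24)^{(p-1)/4}.
\]

Let $o$ be the order of $2$ modulo $p$, so that $p<2^o$. At most half of the $(p-1)/o$ multiples of $o$ in $\Z/(p-1)$ are odd. Hence $i'\leq(p-1)/2o$, and $p^{i'}\leq2^{(p-1)/2}$. Multiplying the two estimates gives
\[
p^{|\cZ|}<2p\,(p/6)^{(p-1)/4}<p^{(p-1)/4},
\]
where the last step uses that $2p<6^{(p-1)/4}$ for $p\geq7$.
\end{proof}

\subsection{A reciprocity law}
Fix $m\geq2$. Call a pair of integers $(a,b)$ \emph{admissible} if $b\geq1$, $\gcd(a,b)=1$, and $a+b$ is odd. For such a pair define
\[
D(a,b)=b^{2m-2}\sum_{\nu\in\Z\setminus b\Z}\frac{(-1)^\nu}{(2\pi i\nu)^{2m-1}\cdot2i\sin(\pi\nu a/b)} .
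\]
The series converges absolutely, and
\begin{equation}\label{eq:symm}
D(a+2b,b)=D(a,b),\qquad D(-a,b)=-D(a,b),\qquad D(a,1)=0 .
\end{equation}
Let $\overline B_s$ be the function of period one that agrees with $B_s$ on $[0,1)$, and put $\beta_s(t)=\overline B_s(t+\frac12)/s!$. Then $\beta_1(t)=t$ for $|t|<\frac12$, $\beta_{2m}(0)=c_m$, and
\begin{equation}\label{eq:fourier}
\beta_s(t)=-\sum_{\nu\neq0}\frac{(-1)^\nu e^{2\pi i\nu t}}{(2\pi i\nu)^s}\qquad(s\geq2).
\end{equation}
The next lemma is a variant, with a half-integer shift, of Apostol's reciprocity law for generalized Dedekind sums \cite{Ap}.

\begin{lemma}\label{lem:recip}
If $(a,b)$ is admissible and $a\geq1$, then
\[
D(a,b)+D(b,a)=-\frac{\Ah_m(a,b)+(2m-1)c_m}{ab}.
\]
\end{lemma}

\begin{proof}
Consider the function $z^{1-2m}/(4\sinh(az/2)\sinh(bz/2))$. The reciprocal of the denominator is bounded on a suitable sequence of expanding squares, and $2m-1\geq3$. So the sum of all residues is zero.

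The residue at $0$ is $\Ah_m(a,b)/ab$. The points $2\pi i\nu/b$ with $b\nmid\nu$ are simple poles, and their residues are the terms of $D(a,b)$. In the same way, the points $2\pi i\nu/a$ with $a\nmid\nu$ contribute $D(b,a)$.

The remaining poles are the points $2\pi i\nu$ with $\nu\neq0$. Since $a+b$ is odd, the denominator at $z=2\pi i\nu+t$ is $(-1)^\nu ab\,t^2(1+O(t^2))$. The residue is therefore $(-1)^\nu(1-2m)/(ab(2\pi i\nu)^{2m})$. By \eqref{eq:fourier}, these residues sum to $(2m-1)c_m/ab$.
\end{proof}

We next compute the character sums of $D(\,\cdot\,,p)$. Let $I=\{\pm2,\pm4,\dots,\pm(p-1)\}$. This is a set of representatives for $\F_p^\times$, and $(a,p)$ is admissible for all $a\in I$.

\begin{lemma}\label{lem:char}
The numbers $D(a,p)$ with $a\in I$ are rational. Let $r$ be even, with $r\not\equiv0,2m\pmod{p-1}$. Then
\[
(2m-2)!\sum_{a\in I}\omega^{1-r}(a)D(a,p)
\]
lies in $\Z_p$ and reduces to $-w_rw_{2m-r}$ modulo $p$.
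\end{lemma}

\begin{proof}
If $\eta\neq1$ is a $p$-th root of unity, then summation by parts gives $(\eta-\eta^{-1})\sum_{|u|<p/2}u\eta^{2u}=p$. Since $a$ is even, we may take $\eta=e^{\pi i\nu a/p}$ whenever $p\nmid\nu$. This gives
\[
\frac1{2i\sin(\pi\nu a/p)}=\sum_{u=1}^{p-1}\beta_1(u/p)\,e^{2\pi i\nu au/p}.
\]
The right-hand side vanishes when $p\mid\nu$. Substituting into the definition of $D$ and using \eqref{eq:fourier}, we find
\[
D(a,p)=-p^{2m-2}\sum_{u=1}^{p-1}\beta_1(u/p)\,\beta_{2m-1}(au/p)\in\Q .
\]
Put $M_s(\chi)=p^{s-1}\sum_{u=1}^{p-1}\chi(u)\beta_s(u/p)$. The change of variable $a\mapsto au$ in $\F_p^\times$ gives
\begin{equation}\label{eq:product}
\sum_{a\in I}\omega^{1-r}(a)D(a,p)=-M_1(\omega^{r-1})\,M_{2m-1}(\omega^{1-r}).
\end{equation}

Let $r'$ be a non-zero even class. The duplication formula $\overline B_s(t+\frac12)=2^{1-s}\overline B_s(2t)-\overline B_s(t)$ and \eqref{eq:kummer} show that
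\[
(s-1)!\,M_s(\omega^{r'-s})=-\bigl(2^{1-s}\omega^{s-r'}(2)-1\bigr)L_p(1-s,\omega^{r'}).
\]
This number lies in $\Z_p$ and reduces to $w_{r'}$. Apply this to the two factors in \eqref{eq:product}, with $(s,r')=(1,r)$ and $(s,r')=(2m-1,2m-r)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:arith}}
Let $4\leq2m\leq p-3$, so that $p\geq7$. Suppose that all coefficients of $\Ah_m(a,b)$ lie in $p\Z_{(p)}$. One of these coefficients is $c_m$, so $c_m\in p\Z_{(p)}$. Equivalently, $2m\in\cZ$.

We claim that $D(a,b)\in p\Z_{(p)}$ for every admissible pair with $b<p$. We use induction on $b$; the case $b=1$ is in \eqref{eq:symm}. If $b>1$, then \eqref{eq:symm} lets us assume that $0<a<b$. Now $ab$ is prime to $p$, so the right-hand side in Lemma \ref{lem:recip} lies in $p\Z_{(p)}$. So does $D(b,a)$, by the inductive hypothesis. This proves the claim.

Now let $a\in I$ be positive. The claim gives $D(p,a)\in p\Z_{(p)}$, and we have $\Ah_m(a,p)\equiv c_ma^{2m}\pmod{p^2}$. Lemma \ref{lem:recip} with $b=p$ then shows that $D(a,p)\in\Z_{(p)}$ and
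\[
D(a,p)\equiv-\frac{c_m}{p}\bigl(a^{2m-1}+(2m-1)a^{-1}\bigr)\pmod p .
\]
Both sides are odd functions of $a$, so this holds for all $a\in I$. For even $r\not\equiv0,2m\pmod{p-1}$ it follows that
\[
\sum_{a\in I}\omega^{1-r}(a)D(a,p)\equiv-\frac{c_m}{p}\sum_{a\in\F_p^\times}\bigl(a^{2m-r}+(2m-1)a^{-r}\bigr)\equiv0\pmod p .
\]
By Lemma \ref{lem:char}, either $r\in\cZ$ or $2m-r\in\cZ$. The same conclusion holds for $r\equiv0$ and $r\equiv2m$, because $2m\in\cZ$. So the sets $\cZ$ and $2m-\cZ$ together cover all $(p-1)/2$ even classes. This contradicts Proposition \ref{prop:count}.\qed

\medskip
This completes the proof of Theorem \ref{thm:local}, and with it the proofs of Theorems D and B. We end with the consequence for the numbers of \cite[Theorem E]{BERW}. Put $N_0=1$, and for $i\geq1$ let $N_i$ be $2^{2i-1}-1$ times the numerator of $|B_{2i}|/2i$. Then $A(m,2)=\gcd\{N_iN_{m-i}:0\leq i\leq m\}$.

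\begin{corollary}\label{cor:gcd}
We have $A(m,2)=1$ for all $m\geq1$.
\end{corollary}

\begin{proof}
We have $N_1=1$, so let $m\geq2$. By the von Staudt--Clausen theorem and Kummer's congruences, no $N_i$ is divisible by $2$, $3$ or $5$, and a prime $p\geq7$ divides $N_i$ exactly when the class of $2i$ lies in $\cZ$. If $2m\leq p-3$, then Theorem \ref{thm:arith} gives an $i$ with $p\nmid N_iN_{m-i}$. If $2m\geq p-1$, then Proposition \ref{prop:count} gives an even $r\in[0,p-3]$ with $r\notin\cZ$ and $2m-r\notin\cZ$, and we take $i=r/2$.
\end{proof}

\begin{thebibliography}{ERW22}

\bibitem[Ap]{Ap} T. M. Apostol, \emph{Generalized Dedekind sums and transformation formulae of certain Lambert series}, Duke Math. J. 17 (1950), 147--157.

\bibitem[Be]{Be} J. C. Becker, \emph{Characteristic classes and $K$-theory}, in Lecture Notes in Math. 428, Springer, 1974.

\bibitem[BS]{BS} H. Bekki and R. Sakamoto, \emph{Harder's denominator problem for $\mathrm{SL}_2(\Z)$ and its applications}, arXiv:2403.05800.

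\bibitem[BERW]{BERW} B. Botvinnik, J. Ebert and O. Randal-Williams, \emph{Infinite loop spaces and positive scalar curvature}, Invent. Math. 209 (2017), 749--835.

\bibitem[Ca]{Ca} L. Carlitz, \emph{A generalization of Maillet's determinant and a bound for the first factor of the class number}, Proc. Amer. Math. Soc. 12 (1961), 256--261.

\bibitem[CSS]{CSS} D. Crowley, T. Schick and W. Steimle, \emph{The Gromoll filtration, Toda brackets and positive scalar curvature}, J. Topol. 11 (2018), 1077--1111.

\bibitem[EF]{EF} J. Ebert and G. Frenck, \emph{The Gromov--Lawson--Chernysh surgery theorem}, Bol. Soc. Mat. Mex. 27 (2021).

\bibitem[ERW19]{ERW19} J. Ebert and O. Randal-Williams, \emph{Infinite loop spaces and positive scalar curvature in the presence of a fundamental group}, Geom. Topol. 23 (2019), 1549--1610.

\bibitem[ERW22]{ERW22} J. Ebert and O. Randal-Williams, \emph{The positive scalar curvature cobordism category}, Duke Math. J. 171 (2022), 2275--2406.

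\bibitem[Hi]{Hi} N. Hitchin, \emph{Harmonic spinors}, Adv. Math. 14 (1974), 1--55.

\bibitem[Ko]{Ko} A. Kono, \emph{A note on the Segal--Becker type splittings}, J. Math. Kyoto Univ. 24 (1984), 381--385.

\bibitem[MS]{MS} I. Madsen and C. Schlichtkrull, \emph{The circle transfer and $K$-theory}, in Geometry and Topology: Aarhus (1998), Contemp. Math. 258, Amer. Math. Soc., 2000.

\bibitem[MT]{MT} I. Madsen and U. Tillmann, \emph{The stable mapping class group and $Q(\CP^\infty_+)$}, Invent. Math. 145 (2001), 509--544.

\bibitem[Me]{Me} T. Mets\"ankyl\"a, \emph{Class numbers and $\mu$-invariants of cyclotomic fields}, Proc. Amer. Math. Soc. 43 (1974), 299--300.

\bibitem[Pe]{Pe} N. Perlmutter, \emph{Parametrized Morse theory and positive scalar curvature}, arXiv preprint, May 2017.

\bibitem[Se]{Se} G. Segal, \emph{The stable homotopy of complex projective space}, Quart. J. Math. Oxford 24 (1973), 1--5.

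\bibitem[Su]{Su} D. Sullivan, \emph{Geometric Topology: Localization, Periodicity and Galois Symmetry. The 1970 MIT Notes}, $K$-Monographs in Mathematics 8, Springer, 2005.

\bibitem[Wa]{Wa} L. C. Washington, \emph{Introduction to Cyclotomic Fields}, 2nd ed., Graduate Texts in Math. 83, Springer, 1997.

\end{thebibliography}

\end{document}
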